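# Kitaoka's conjecture for non-classical ternary quadratic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many totally real number fields admit a universal ternary quadratic lattice. The lattice is not assumed to be classical or free, and the proof is unconditional. The main step shows that no such lattice exists over a field of sufficiently large degree.

## 1. Introduction

Let $K$ be a totally real number field of degree $d$ and discriminant $\Delta$. Let $\mathcal O$ be its ring of integers and $\mathcal O^+$ the set of totally positive elements of $\mathcal O$.

A *lattice* is a finitely generated $\mathcal O$-module $L$ in a totally positive definite quadratic space over $K$. We write $Q$ for the quadratic form and $B$ for the bilinear form with $B(x,x)=Q(x)$. The lattice is *integral* if $Q(L)\subset\mathcal O$, *classical* if $B(L,L)\subset\mathcal O$, and *universal* if $Q(L\setminus\{0\})=\mathcal O^+$. Free integral lattices correspond to forms $\sum_{i\le j}a_{ij}x_ix_j$ with $a_{ij}\in\mathcal O$. Such a form is classical when $2\mid a_{ij}$ for all $i<j$.

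In the early 1990s Kitaoka conjectured that only finitely many totally real fields admit a universal ternary form. The conjecture is studied both for classical forms and, as stated in [KKPYZ], for all integral lattices.

**Previous results.**

- For classical forms, Chan, Kim and Raghavan [CKR] settled the quadratic case. After further progress in [KKK] and [KK], Kala, Kominers, Oller and Yatsyna [KKOY] proved that only $\mathbb Q(\sqrt2)$, $\mathbb Q(\sqrt3)$ and $\mathbb Q(\sqrt5)$ admit a universal classical ternary form.
- For general lattices, Earnest and Khosravani [EK] excluded fields of odd degree.
- Kim, Kim and Park [KKP] proved finiteness among quadratic fields. Kala, Krásenský, Park, Yatsyna and Żmija [KKPYZ] reduced the candidates to 13.
- Kala and Yatsyna [KY] proved finiteness in each fixed degree.

The non-classical conjecture is recorded as open in [KKOY]. The classical proof uses the fact that a vector with $Q(v)=1$ splits off orthogonally, which fails for general lattices. The answer is also different: there is a universal ternary form over $\mathbb Q(\sqrt{13})$, and Krásenský and Scharlau have announced examples over two quartic fields (see [KKPYZ]).

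**New results.** We prove the general conjecture.

**Theorem A.** *Only finitely many totally real number fields admit a universal ternary lattice.*

In view of [KY], it suffices to bound the degree. Write $\mathfrak vL$ for the volume ideal of $L$ and $N$ for the absolute norm.

**Theorem B.** *There is an effectively computable absolute constant $d_0$ with the following property. If $d\ge d_0$, then every integral ternary lattice $L$ over $K$ fails to represent some $\alpha\in\mathcal O^+$ with*
$$N\alpha<14^{-d}\,\Delta^2\,N(\mathfrak vL).$$

The proof shows more. Either $L$ misses a totally positive unit, or it represents a weighted proportion of at most $0.995^d$ of the totally positive integers in this range, counted modulo squares of units. We do not compute $d_0$ or determine the list of fields in Theorem A.

**Method.** The plan resembles the work of Kane and Sun [KS] on almost universal ternary sums over $\mathbb Z$, which builds on Duke and Schulze-Pillot [DS]. They split a ternary theta series into three parts:

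1. a main term;
2. an exceptional part, made of unary theta series and so supported on finitely many square classes;
3. a remainder, which is bounded analytically.

They analyse the exceptional part separately, using spinor norms.

We use a split of this shape to prove non-representation. The estimates of Siegel and Duke used in [KS] concern a fixed field, and both our split and our estimates differ from theirs. We average the theta series modulo units and decompose its Poisson dual into unary theta series, one for each line in the dual lattice. A subexponential number of lines are exceptional and are treated one at a time. The others are controlled by a point count that is uniform in $K$. The spinor norm enters through a bound for the totally positive units. The estimates also rely on Zimmert's method for bounding regulators [Z].

## 2. Preliminaries

Let $U$ be the unit group, $U^+$ the group of totally positive units, $U^2$ the group of squares of units, $\mathfrak d$ the different and $R$ the regulator. Put
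$$\delta=\Delta^{1/d},\qquad \rho=2^{d-1}R,\qquad q=[U^+:U^2].$$
The letter $\sigma$ runs over the real embeddings of $K$. The symbol $\int_{(c)}$ denotes $\frac1{2\pi i}$ times the integral upwards along $\operatorname{Re}s=c$.

### Quoted results

**(F1)** [KY, Theorem 3]. For each $d$, only finitely many totally real fields of degree $d$ admit a universal ternary lattice, classical or not.

**(F2)** [Od]. For totally real fields, $\delta\ge60+o(1)$ as $d\to\infty$, effectively. We use only that $\delta\ge50$ for large $d$.

**(F3)** (Hecke; see [N, Chapter VII].) For an ideal class $C$, let $\zeta(s,C)=\sum N\mathfrak a^{-s}$, summed over the integral ideals in $C$. The function
$$\xi(s,C)=(\delta/\pi)^{ds/2}\,\Gamma(s/2)^d\,\zeta(s,C)$$
is holomorphic apart from simple poles at $0$ and $1$, and its residue at $1$ is $\rho$. It is bounded in vertical strips away from the poles, and $\xi(1-s,C)=\xi(s,[\mathfrak d]C^{-1})$.

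**(F4)** (Hecke; same reference.) Let $\chi(\alpha)=\prod_\sigma\operatorname{sgn}(\sigma\alpha)^{e_\sigma}$, with $e_\sigma\in\{0,1\}$, be a sign character that is trivial on $U$. Put
$$D_\chi(s)=\sum_{\alpha\in(\mathcal O\setminus0)/U}\chi(\alpha)|N\alpha|^{-s}.$$
This function is entire if $\chi\neq1$. If $\chi=1$, its only pole is a simple one at $s=1$, with residue $\rho\,\delta^{-d/2}$. It has polynomial growth in vertical strips. For $\operatorname{Re}s<0$,
$$D_\chi(s)=\epsilon_\chi\,\delta^{-d/2}\pi^{d(s-1/2)}\prod_\sigma\frac{\Gamma\big(\frac{1-s+e_\sigma}2\big)}{\Gamma\big(\frac{s+e_\sigma}2\big)}\sum_{\alpha\in(\mathfrak d^{-1}\setminus0)/U}\chi(\alpha)|N\alpha|^{s-1},\qquad|\epsilon_\chi|=1.$$

### Gamma factors

The product formula $|\Gamma(u+it)|^2=\Gamma(u)^2\prod_{n\ge0}\big(1+t^2/(u+n)^2\big)^{-1}$ gives
$$\left|\frac{\Gamma(u\pm it)}{\Gamma(v+it)}\right|\le\frac{\Gamma(u)}{\Gamma(v)}\qquad(0<u\le v,\ t\in\mathbb R).\tag{1}$$

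For $c>0$, the function $\Gamma(s)/\Gamma(s+c)$ is the Mellin transform of $(1-t)^{c-1}/\Gamma(c)$ on $(0,1)$. Likewise $1/(s+c)$ is the Mellin transform of $t^c$ on $(0,1)$. Products of Mellin transforms correspond to multiplicative convolutions, which preserve nonnegativity.

### Heights

Write a lattice of rank $r$ as $M=\mathfrak a_1x_1\oplus\dots\oplus\mathfrak a_rx_r$. Its volume ideal and its height are
$$\mathfrak vM=(\mathfrak a_1\cdots\mathfrak a_r)^2\det\big(B(x_i,x_j)\big),\qquad H(M)=N(\mathfrak vM)^{1/(2d)}.$$
Let $M^\#=\{x\in KM:B(x,M)\subset\mathcal O\}$. As a $\mathbb Z$-lattice with the form $\operatorname{Tr}\circ\, Q$, the module $M$ has covolume $(\delta^{r/2}H(M))^d$ and dual $\mathfrak d^{-1}M^\#$.

A sublattice $P\subset M$ is *primitive* if $P=M\cap KP$. A *line* is a primitive sublattice of rank 1, and a *plane* is one of rank 2. For primitive $P$, we identify $M/P$ with the orthogonal projection of $M$ to $P^\perp$. Then $(M/P)^\#=M^\#\cap P^\perp$, and the usual determinant identities give
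$$H(M^\#)=\frac1{H(M)},\qquad H(M)=H(P)H(M/P),\qquad H(M^\#\cap P^\perp)=\frac{H(P)}{H(M)}.\tag{2}$$
Enlarging a lattice without changing its rank does not increase its height. Neither does replacing a lattice of rank 1 by a nonzero orthogonal projection of it.

From now on, $L$ is an integral ternary lattice and $\tau=H(L)$. For a lattice $M\subset KL$ of rank $r$, put
$$h(M)=(2\tau)^rH(M).$$

**Lemma 1.** *We have $\tau\ge\frac12$ and $h(L^\#)\ge2$. Every line $\ell\subset L^\#$ has $h(\ell)\ge1$, and every plane $P\subset L^\#$ has $h(P)\ge2$.*

*Proof.* Let $M=\bigoplus\mathfrak a_ix_i$ be integral. Then $a_i=Q(x_i)\in\mathfrak a_i^{-2}$ and $b_{ij}=2B(x_i,x_j)\in(\mathfrak a_i\mathfrak a_j)^{-1}$. In ranks 2 and 3, four times the Gram determinant equals, respectively,
$$4a_1a_2-b_{12}^2,\qquad 4a_1a_2a_3+b_{12}b_{13}b_{23}-a_1b_{23}^2-a_2b_{13}^2-a_3b_{12}^2.$$
So $4\,\mathfrak vM\subset\mathcal O$ and $H(M)\ge\frac12$ in these ranks. In rank 1 we have $H(M)\ge1$.

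Thus $\tau\ge\frac12$ and $h(L^\#)=8\tau^2\ge2$. Applying (2) with $M=L^\#$ gives
$$h(\ell)=2H(L\cap\ell^\perp)\ge1,\qquad h(P)=4\tau H(L\cap P^\perp)\ge2.\qquad\square$$

## 3. Units and the spinor norm

**Lemma 2.** *If $L$ represents every totally positive unit, then $q\le4$.*

*Proof.* Suppose $v\in L$ and $Q(v)=\varepsilon\in U^+$. The reflection $r_v(x)=x-2B(x,v)\varepsilon^{-1}v$ preserves $L$, because $2B(L,L)\subset\mathcal O$. Choose $e\in L$ with $Q(e)=1$. Then $r_vr_e\in SO(L)$ has spinor norm $\varepsilon K^{\times2}$.

The group $U^+/U^2$ injects into $K^\times/K^{\times2}$. It therefore embeds in the image of $SO(L)$ under the spinor norm. Now $SO(L)$ is a finite subgroup of $SO_3(\mathbb R)$, so it is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. Each of these groups is generated by two elements, so its image in $K^\times/K^{\times2}$ has order at most 4. $\square$

## 4. Counting lines uniformly in the field

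Put
$$A_d=2d(d+1)e^{6\sqrt d},$$
which grows subexponentially in $d$. The next lemma is in the spirit of the uniform bounds of Loher and Masser [LM]. Its proof combines a Vandermonde determinant with an averaging argument of Blichfeldt–Elias type.

**Lemma 3.** *Let $M$ be any lattice of rank 2, and let $\lambda>0$. The number of lines $\ell\subset M$ with $H(\ell)\le\lambda$ is at most $A_dT^d$, where*
$$T=\max\Big(1,\frac{\lambda^2}{2H(M)}\Big).$$

*Proof.* Consider only lines of height at most $\lambda$. For each $\sigma$, identify the Euclidean plane $M\otimes_\sigma\mathbb R$ with $\mathbb C$. If $\ell$ has direction $e^{i\theta}$ in this plane, put $z_\sigma(\ell)=e^{2i\theta}$. Then $|z_\sigma(\ell)-z_\sigma(\ell')|$ is twice the sine of the angle between $\ell$ and $\ell'$. Hence, for $\ell\ne\ell'$,
$$\prod_\sigma|z_\sigma(\ell)-z_\sigma(\ell')|=\left(\frac{2H(\ell+\ell')}{H(\ell)H(\ell')}\right)^d\ge T^{-d}.\tag{3}$$

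Define $m>0$ and $r\in(0,1)$ by
$$e^m=(1-r^2)^{-d}=(d+1)\,T^de^{3\sqrt d}.$$
Let $\mathbb T$ be the unit circle and $d\omega$ the Haar probability measure on $\mathbb T^d$. For $\omega\in\mathbb T^d$, consider the product of Poisson kernels
$$\Pi_\ell(\omega)=\prod_\sigma\frac{1-r^2}{|z_\sigma(\ell)-r\omega_\sigma|^2}.$$
Put $\Omega_\ell=\{\omega:|\log\Pi_\ell(\omega)-m|<3\sqrt d\}$. On $\Omega_\ell$ we have $\Pi_\ell>(d+1)T^d$.

*Each $\omega$ lies in at most $d$ of the sets $\Omega_\ell$.* The map $g_\sigma(z)=(z-r\omega_\sigma)/(1-r\overline{\omega_\sigma}z)$ preserves $\mathbb T$. For $z,z'\in\mathbb T$ it satisfies
$$|g_\sigma(z)-g_\sigma(z')|=\frac{(1-r^2)\,|z-z'|}{|z-r\omega_\sigma|\,|z'-r\omega_\sigma|}.$$
Suppose that $\omega\in\Omega_{\ell_i}$ for $k=d+1$ distinct lines $\ell_i$, and put $w_{\sigma i}=g_\sigma(z_\sigma(\ell_i))$. By (3), for $i\ne j$,
$$\prod_\sigma|w_{\sigma i}-w_{\sigma j}|\ge T^{-d}\sqrt{\Pi_{\ell_i}(\omega)\Pi_{\ell_j}(\omega)}>k.$$
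The product over all pairs $i<j$ therefore exceeds $k^{k(k-1)/2}=k^{kd/2}$. But Hadamard's inequality for the Vandermonde determinant gives $\prod_{i<j}|w_{\sigma i}-w_{\sigma j}|\le k^{k/2}$ for each $\sigma$. This is a contradiction.

*Each $\Omega_\ell$ has Haar measure at least $\frac12e^{-m-3\sqrt d}$.* After a rotation, assume that all $z_\sigma(\ell)=1$. Under the probability measure $\Pi_\ell\,d\omega$, the coordinates $\omega_\sigma$ are independent. Each is distributed as $(w+r)/(1+rw)$ with $w$ uniform on $\mathbb T$, and the corresponding factor of $\Pi_\ell$ equals $|1+rw|^2/(1-r^2)$.

By its Fourier series, $\log|1+rw|^2$ has mean $0$ and variance $2\sum_{n\ge1}r^{2n}/n^2<4$. So $\log\Pi_\ell$ has mean $m$ and variance less than $4d$. Chebyshev's inequality gives $\int_{\Omega_\ell}\Pi_\ell\,d\omega\ge\frac12$. Since $\Pi_\ell<e^{m+3\sqrt d}$ on $\Omega_\ell$, the claim follows.

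Together, the two claims bound the number of lines by $2de^{m+3\sqrt d}=A_dT^d$. $\square$

The ratio $\lambda^2/H(M)$ is invariant under rescaling, so Lemma 3 also holds with $h$ in place of $H$.

**Lemma 4.** *For $\lambda\ge1$, the number $n(\lambda)$ of lines $\ell\subset L^\#$ with $h(\ell)\le\lambda$ satisfies*
$$n(\lambda)\le4A_d^2\,(1+2d\log\lambda)\,\max(1,\lambda^3/4)^d.$$

*Proof.* We may assume that there is such a line $p$. Put $u=h(p)$, so that $1\le u\le\lambda$.

Any other such line $\ell$ lies in a unique plane $P\supset p$. This plane is determined by the line $P/p$ of the binary lattice $L^\#/p$. The line $P/p$ contains the projection of $\ell$, so $h(P/p)\le\lambda$. By (2) and Lemma 1,
$$h(P/p)=\frac{h(P)}u\ge\frac2u>\frac1\lambda,\qquad h(L^\#/p)\ge\frac2u.$$

Cover $[2/u,\lambda]$ by at most $1+2d\log\lambda$ intervals $(e^{-1/d}y,\,y]$ with $2/u\le y\le\lambda$. Fix one of them. By Lemma 3 applied to $L^\#/p$, the number of planes $P\supset p$ with $h(P/p)$ in this interval is at most
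$$A_d\max(1,uy^2/4)^d.$$
Each of these planes has $h(P)>e^{-1/d}uy$. By Lemma 3 again, it contains at most
$$eA_d\max\big(1,\lambda^2/(2uy)\big)^d$$
lines with $h(\ell)\le\lambda$. Since $u,y\le\lambda$ and $uy\ge2$, the product of the two maxima is
$$\max\Big(1,\ \frac{uy^2}4,\ \frac{\lambda^2}{2uy},\ \frac{\lambda^2y}8\Big)\le\max\Big(1,\frac{\lambda^3}4\Big).$$
Sum over the intervals and add 1 for the line $p$. $\square$

Call a line $\ell\subset L^\#$ *exceptional* if $h(\ell)^3\le4$, and *ordinary* otherwise. Lemma 4 gives
$$\#\{\text{exceptional lines}\}\ll dA_d^2.\tag{4}$$
For fixed $\beta>0$, partial summation and Lemma 4 give
$$\sum_{\ell\text{ ordinary}}h(\ell)^{-(3+\beta)d}\le(3+\beta)d\int_{4^{1/3}}^\infty\frac{n(\lambda)\,d\lambda}{\lambda^{(3+\beta)d+1}}\ll_\beta A_d^2\,4^{-d}.\tag{5}$$

**Convention.** In what follows, $\beta>0$ is a sufficiently small absolute constant. Implied constants, and the meaning of "large $d$", depend only on $\beta$. They are independent of $K$ and $L$ and are effective.

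## 5. A bound for partial zeta functions

The next lemma is obtained by Zimmert's method [Z]. We need the partial zeta function to remain in the final inequality, so we give the proof.

**Lemma 5.** *For every sufficiently small $\beta>0$, all large $d$ and every ideal class $C$,*
$$\zeta(1+\beta,C)\le7^{-d}\rho.$$

*Proof.* Put $y=0.141$, $C'=[\mathfrak d]C^{-1}$ and
$$F(s)=\frac{s}{(s+\beta)(s+1+4\beta)^2}.$$
Consider
$$I=\int_{(2)}\xi(s,C')\,(\delta/\pi)^{d(s-1)/2}\,y^{ds}\,\Gamma\big(\tfrac{s+1+4\beta}2\big)^{-d}F(s)\,ds.$$
We have
$$\frac{\Gamma(\frac s2)^d\,F(s)}{\Gamma(\frac{s+1+4\beta}2)^d}=\left(\frac{\Gamma(\frac s2)}{\Gamma(\frac{s+1+4\beta}2)}\right)^{d-1}\frac{\Gamma(\frac{s+2}2)}{\Gamma(\frac{s+3+4\beta}2)}\cdot\frac1{s+\beta}\cdot\frac1{s+1+4\beta}.$$
Each factor on the right is the Mellin transform of a nonnegative function. Integrating the Dirichlet series term by term therefore gives $I\ge0$.

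By (F3), the integrand of $I$ also equals
$$\zeta(1-s,C)\,y^{ds}\left(\frac{\Gamma(\frac{1-s}2)}{\Gamma(\frac{s+1+4\beta}2)}\right)^dF(s).$$
On $\operatorname{Re}s=-2\beta$ the gamma quotient has modulus 1. So the integrand divided by $F$ is bounded on both edges of the strip $-2\beta\le\operatorname{Re}s\le2$. By Phragmén–Lindelöf it is bounded in the strip away from its poles. Since $F(s)=O(|s|^{-2})$, we may move the contour to $\operatorname{Re}s=-2\beta$.

The new integral is $O\big(y^{-2\beta d}\zeta(1+\beta,C)\big)$. We cross poles at $s=1$ and $s=-\beta$, while the pole at $0$ is cancelled by $F$. The residue of $F$ at $-\beta$ is negative. Put
$$G=\Gamma\big(\tfrac{1+\beta}2\big)\big/\Gamma\big(\tfrac{1+3\beta}2\big).$$
Then $I\ge0$ yields
$$\zeta(1+\beta,C)\Big(c_1(Gy^{-\beta})^d-c_2\,y^{-2\beta d}\Big)\le F(1)\,\rho\left(\frac y{\Gamma(1+2\beta)}\right)^d,\tag{6}$$
where $c_1,c_2>0$ depend only on $\beta$.

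Let $\gamma$ be Euler's constant. Since $\Gamma'(\frac12)/\Gamma(\frac12)=-\log(4e^\gamma)$,
$$\log(Gy^\beta)=\beta\log(4e^\gamma y)+O(\beta^2).$$
Here $4e^\gamma y>7.12\cdot0.141>1$. So $Gy^\beta>1$ for small $\beta$, and the first term in the bracket in (6) dominates for large $d$. Hence
$$\zeta(1+\beta,C)\ll\rho\left(\frac{y^{1+\beta}}{G\,\Gamma(1+2\beta)}\right)^d.$$
As $\beta\to0$, the base on the right tends to $0.141<1/7$. $\square$

## 6. Counting totally positive integers

Put
$$a=\frac32+\beta,\qquad\Phi(s)=\left(\frac{\Gamma(s)}{\Gamma(s+a)}\right)^d\frac1{(s+1)^2},\qquad W(t)=\int_{(2)}\Phi(s)t^{-s}\,ds.$$
By the remarks after (1), $W$ is positive on $(0,1)$ and vanishes on $[1,\infty)$. Set
$$X=\frac{\delta^2\tau^2}{14},\qquad\mathcal M=\rho\left(\frac X{\delta^{1/2}\,\Gamma(a+1)}\right)^d.$$
Then $X^d=14^{-d}\Delta^2N(\mathfrak vL)$, and $X\ge\delta^2/56$ by Lemma 1. We shall compare the two sums
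$$S_+=\sum_{\alpha\in\mathcal O^+/U^2}W\Big(\frac{N\alpha}{X^d}\Big),\qquad S_L=\sum_{v\in(L\setminus0)/U}W\Big(\frac{NQ(v)}{X^d}\Big).$$

**Proposition 6.** *If $\beta$ is sufficiently small and $d$ is large, then*
$$S_+=\Big(\frac14+O\big(q\cdot0.8^d\big)\Big)\mathcal M.$$

*Proof.* The signatures of units form a subgroup of index $q$ in $\{\pm1\}^d$. So exactly $q$ sign characters $\chi$ are trivial on $U$. The sum $\sum_\chi\chi(\alpha)$ equals $q$ if $\alpha$ has a totally positive associate, and $0$ otherwise. In the first case, $\alpha$ has exactly $q$ totally positive associates modulo $U^2$. Therefore
$$S_+=\sum_\chi\int_{(2)}D_\chi(s)X^{ds}\Phi(s)\,ds.\tag{7}$$

We bound $D_\chi$ by convexity. On $\operatorname{Re}s=1+\beta$, Lemma 5 gives $|D_\chi(s)|\le7^{-d}\rho$. On $\operatorname{Re}s=-\beta$, for $e\in\{0,1\}$, the recurrence for $\Gamma$ and (1) give
$$\left|\frac{\Gamma(\frac{1-s+e}2)}{\Gamma(\frac{s+e}2)}\right|\le|s+e|\,\frac{\Gamma(\frac{1+\beta+e}2)}{2\,\Gamma(\frac{2-\beta+e}2)}\le|s+1|.$$
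The last inequality holds for small $\beta$, because at $\beta=0$ the fraction equals $\sqrt\pi/2$ or $1/\sqrt\pi$. So on this line (F4) and Lemma 5 give
$$|D_\chi(s)|\le7^{-d}\rho\,\big((\delta/\pi)^{1/2+\beta}\,|s+1|\big)^d.$$

The function $f(s)=(s-1)(s+1)^{-d-1}D_\chi(s)$ is holomorphic and of polynomial growth in the strip $-\beta\le\operatorname{Re}s\le1+\beta$. Its modulus is at most $14^{-d}\rho$ on the right edge and at most $2\cdot7^{-d}\rho\,(\delta/\pi)^{(1/2+\beta)d}$ on the left edge. Hence $f$ is bounded in the strip, and the three-lines theorem gives
$$|D_\chi(s)|\le6\rho\left(\frac{|s+1|\,(\delta/\pi)^{1/4+\beta/2}}{7\sqrt2}\right)^d\qquad(\operatorname{Re}s=\tfrac12).$$
On the same line, (1) gives
$$\left|\frac{(s+1)\Gamma(s)}{\Gamma(s+a)}\right|=\left|\frac{s+1}s\right|\left|\frac{\Gamma(s+1)}{\Gamma(s+a)}\right|\le\frac{3\,\Gamma(\frac32)}{\Gamma(a+\frac12)}.$$

Move each contour in (7) to $\operatorname{Re}s=\frac12$. This is allowed because $f$ is bounded and $\Phi$ decays like $|s|^{-ad-2}$. The only pole crossed is at $s=1$ for $\chi=1$, and it contributes $\mathcal M/4$. Since $X^{-1/2}\le\sqrt{56}/\delta$, each remaining integral is $O(\kappa^d\mathcal M)$, where
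$$\kappa=\frac{\sqrt{28}}7\cdot\frac{3\,\Gamma(\frac32)\,\Gamma(a+1)}{\Gamma(a+\frac12)}\cdot\pi^{-1/4-\beta/2}\,\delta^{-1/4+\beta/2}.$$
This decreases as $\delta$ grows, and $\delta\ge50$ by (F2). At $\delta=50$ and $\beta=0$ it equals
$$\frac{\sqrt{28}}7\cdot\frac{9\pi}8\cdot(50\pi)^{-1/4}<0.76.$$
So $\kappa\le0.8$ for small $\beta$. $\square$

## 7. Counting lattice vectors

**Proposition 7.** *If $\beta$ is sufficiently small and $d$ is large, then every integral ternary lattice $L$ satisfies*
$$S_L\ll dA_d^2\cdot0.99^d\,\mathcal M.$$

*Proof.* **Step 1: the functional equation.** For a ternary lattice $M$ and $y\in\mathbb R_{>0}^d$, put $Ny=\prod_\sigma y_\sigma$ and
$$\theta_M(y)=\sum_{v\in M}\exp\Big(-\pi\sum_\sigma y_\sigma\,\sigma(Q(v))\Big).$$
With $L^*=\mathfrak d^{-1}L^\#$, Poisson summation gives
$$\theta_L(y)=(\delta^{3/2}\tau)^{-d}(Ny)^{-3/2}\,\theta_{L^*}(y^{-1}).$$

For $\operatorname{Re}s>\frac32$, define
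$$Z_M(s)=\sum_{v\in(M\setminus0)/U}\big(NQ(v)\big)^{-s},\qquad\Lambda_M(s)=\pi^{-ds}\,\Gamma(s)^d\,Z_M(s).$$
Unfolding gives
$$2\Lambda_M(s)=\int_{\mathbb R_{>0}^d/U^2}\big(\theta_M(y)-1\big)(Ny)^s\prod_\sigma\frac{dy_\sigma}{y_\sigma}.$$
The measure here is $d(Ny)/Ny$ times a measure of total mass $\rho$ on the compact group $\{Ny=1\}/U^2$.

Split the integral at $Ny=1$ and apply the Poisson formula, as in Hecke's proof of (F3). This shows that $\Lambda_L$ continues meromorphically, is bounded in vertical strips away from its poles, and satisfies
$$\Lambda_L(s)=(\delta^{3/2}\tau)^{-d}\,\Lambda_{L^*}(s'),\qquad\text{where } s'=\tfrac32-s.\tag{8}$$
Its only poles are simple ones at $0$ and $\frac32$, with residues $-\rho/2$ and $(\rho/2)(\delta^{3/2}\tau)^{-d}$ respectively.

**Step 2: decomposition into lines.** Every nonzero $v\in L^*$ lies in $\mathfrak d^{-1}\ell$ for a unique line $\ell\subset L^\#$. Write $\mathcal Ov=\mathfrak a\mathfrak d^{-1}\ell$. This identifies the nonzero vectors of $\mathfrak d^{-1}\ell$, modulo $U$, with the integral ideals $\mathfrak a$ in one ideal class $C_\ell$. Moreover,
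$$NQ(v)=(N\mathfrak a)^2\,\Delta^{-2}H(\ell)^{2d}=(N\mathfrak a)^2\Big(\frac{h(\ell)}{2\tau\delta}\Big)^{2d}.$$
Hence, for $\operatorname{Re}s'>\frac32$,
$$Z_{L^*}(s')=(2\tau\delta)^{2ds'}\sum_\ell h(\ell)^{-2ds'}\,\zeta(2s',C_\ell).\tag{9}$$

By Mellin inversion,
$$S_L=\int_{(2)}\Lambda_L(s)\,(\pi X)^{ds}\,\Gamma(s+a)^{-d}\,\frac{ds}{(s+1)^2}.$$
On $\operatorname{Re}s=-\beta/2$, the numbers $s'$ and $s+a$ are complex conjugates. By (8) and (1), the function $\Lambda_L(s)\Gamma(s+a)^{-d}$ is therefore bounded on this line and on $\operatorname{Re}s=2$. By Phragmén–Lindelöf, we may move the contour to $\operatorname{Re}s=-\beta/2$.

The residue at $0$ is negative, and we discard it. Substituting (8), (9) and $X=\delta^2\tau^2/14$, we obtain
$$\frac{S_L}{\mathcal M}\le\frac2{25}\,\kappa_0^d+\sum_\ell I_\ell.\tag{10}$$
The first term comes from the pole at $\frac32$, with
$$\kappa_0=\frac{\pi^{3/2}\,\Gamma(a+1)}{\sqrt{14}\;\Gamma(a+\frac32)}.$$
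The other terms are
$$I_\ell=\int_{(-\beta/2)}b(s)^d\,h(\ell)^{-2ds'}\,\frac{\zeta(2s',C_\ell)}\rho\,\frac{ds}{(s+1)^2},$$
where
$$b(s)=14\,\Gamma(a+1)\Big(\frac4\pi\Big)^{s'}\Big(\frac\pi{14}\Big)^s\frac{\Gamma(s')}{\Gamma(s+a)}.$$
All powers of $\delta$ and $\tau$ have cancelled, because $2s+2s'=3$.

Throughout the strip $-\beta/2\le\operatorname{Re}s\le1-\beta/2$, inequality (1) and Lemma 5 give
$$|b(s)|\le b(\operatorname{Re}s),\qquad|\zeta(2s',C_\ell)|\le7^{-d}\rho.\tag{11}$$

**Step 3: ordinary lines.** On the line of integration, $\operatorname{Re}(2s')=3+\beta$. By (11) and (5),
$$\sum_{\ell\text{ ordinary}}|I_\ell|\ll A_d^2\,\kappa_1^d,\qquad\kappa_1=\frac{b(-\beta/2)}{4\cdot7}.$$

**Step 4: exceptional lines.** For each exceptional $\ell$, move the contour in $I_\ell$ to $\operatorname{Re}s=1-\beta/2$. No pole is crossed, and (11) justifies the shift. Since $h(\ell)\ge1$, the bounds (11) and (4) give
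$$\sum_{\ell\text{ exceptional}}|I_\ell|\ll dA_d^2\,\kappa_2^d,\qquad\kappa_2=\frac{b(1-\beta/2)}7.$$

**Step 5: the constants.** The numbers $\kappa_0,\kappa_1,\kappa_2$ depend only on $\beta$, and are continuous at $\beta=0$. At $\beta=0$ we have $a=\frac32$ and $\Gamma(a+1)=\frac34\sqrt\pi$, so $b(0)=84/\pi$ and $b(1)=2\pi$. Their values at $\beta=0$ are therefore
$$\kappa_0=\frac{3\pi^2}{8\sqrt{14}}=0.9891\ldots,\qquad\kappa_1=\frac3\pi=0.9549\ldots,\qquad\kappa_2=\frac{2\pi}7=0.8975\ldots.$$
For small $\beta$, all three are less than $0.99$. The proposition now follows from (10). $\square$

## 8. Proofs of the theorems

**Proof of Theorem B.** Fix $\beta$ small enough for Lemma 5 and Propositions 6 and 7, and let $d$ be large. By (F2), $X\ge50^2/56>1$. So if $L$ fails to represent some totally positive unit, that unit is the required $\alpha$.

Otherwise $q\le4$ by Lemma 2, and Proposition 6 gives $S_+\ge\mathcal M/5$. Let $S_{\rm rep}$ be the part of $S_+$ coming from the classes $\alpha\in\mathcal O^+/U^2$ that $L$ represents. The map $v\mapsto Q(v)$ sends $(L\setminus0)/U$ onto these classes. Since $W\ge0$, we have $S_{\rm rep}\le S_L$. Proposition 7 now gives
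$$\frac{S_{\rm rep}}{S_+}\ll d^5e^{12\sqrt d}\cdot0.99^d.$$
Hence $S_{\rm rep}\le0.995^dS_+$ for all $d\ge d_0$, where $d_0$ is an effective absolute constant. In particular, some $\alpha\in\mathcal O^+$ with $W(N\alpha/X^d)>0$ is not represented by $L$. This element satisfies
$$N\alpha<X^d=14^{-d}\Delta^2N(\mathfrak vL).\qquad\square$$

**Proof of Theorem A.** By Theorem B, a totally real field with a universal ternary lattice has degree less than $d_0$. By (F1), each such degree contributes only finitely many fields. $\square$

Over a fixed field there are only finitely many isometry classes of universal ternary lattices [E, Corollary 1]. Combining this with Theorem A gives the following.

**Corollary.** *Up to isomorphism, there are only finitely many pairs $(K,L)$ in which $K$ is a totally real number field and $L$ is a universal ternary lattice over $K$.*
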